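\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator*{\EE}{\mathbb{E}}
\DeclareMathOperator{\cor}{cor}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ta}{\mathsf{a}}
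\newcommand{\tb}{\mathsf{b}}
\newcommand{\tc}{\mathsf{c}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\e}{\varepsilon}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\sumq}{\sideset{}{^*}\sum_{\bq}}

\title[Morphic sequences and the M\"obius function]{Morphic sequences are orthogonal\\ to the M\"obius function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Sarnak's conjecture for all morphic sequences, that is, for codings of fixed points of arbitrary substitutions. The substitution need not have constant length or be primitive, and the averages are the ordinary ones rather than logarithmic. The estimate holds in almost all short intervals and is uniform under twists by linear phases. In particular, the product of the M\"obius function and a morphic sequence is a good weight for the mean ergodic theorem. The same holds for every linearly recurrent subshift $(X,T)$ such that $T^p$ is minimal for all large primes $p$.
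\end{abstract}

\maketitle

\section{Introduction}

Sarnak \cite{Sar} conjectured that the M\"obius function $\mu$ does not correlate with any deterministic sequence. This means that if $(X,T)$ is a topological dynamical system of entropy zero, then
\begin{equation}\label{eq:sarnak}
\EE_{n<N}\mu(n)F(T^nx)\to0\quad\text{as }N\to\infty
\end{equation}
for all $F\in C(X)$ and $x\in X$. (For the notation, see the end of this section; for a survey, see \cite{FKL}.) Systems generated by substitutions are among the basic test cases.

For substitutions of constant length, which produce the automatic sequences, the conjecture is a theorem of M\"ullner \cite{Mul}. It was preceded by results on the Thue--Morse sequence \cite{DT}, the Rudin--Shapiro sequence \cite{MauR} and bijective substitutions \cite{FKLM}, and was extended to other multiplicative functions in \cite{LM}. Correlations of automatic sequences are by now well understood in other directions too. Eisner and Konieczny \cite{EK} estimated correlations with polynomial phases and deduced weighted ergodic theorems, and Byszewski, Konieczny and M\"ullner \cite{BKM} estimated the Gowers norms. All of this work depends on expansions in an integer base.

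A general substitution produces a \emph{morphic} sequence, and here such expansions are not available. The associated system can be weakly mixing, so that there is no odometer or other rotation underneath it. Property \eqref{eq:sarnak} is known for systems with discrete spectrum \cite{HWZ}, for the Zeckendorf sum of digits \cite{DMS}, for certain rank one systems including Chacon's \cite{Bou,ELR14}, and for particular interval exchanges \cite{FM}. The strongest general result is that of Frantzikinakis and Host \cite{FH}, which covers all zero entropy systems with countably many ergodic measures, but only with logarithmic averages. To our knowledge, \eqref{eq:sarnak} has remained open for morphic sequences, even when the substitution is primitive. The aim of this paper is to prove it.

\begin{alphatheorem}\label{thm:A}
Let $a\colon\NN_0\to\CC$ be a morphic sequence. Then
$$
\sup_{\alpha\in\RR}\abs{\EE_{n<N}\mu(n)a(n)e(n\alpha)}\to0\quad\text{as }N\to\infty.
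$$
\end{alphatheorem}

\begin{remark*}
By the spectral theorem, $\EE_{n<N}\mu(n)a(n)U^n\to0$ in norm for every unitary operator $U$. Thus $\mu(n)a(n)$ is a good weight for the mean ergodic theorem, with limit $0$. Theorem \ref{thm:A} also holds for the Liouville function $\sum_{d^2\mid n}\mu(n/d^2)$, because each sequence $a(d^2n)$ is again morphic \cite[Sec.\ 7.9]{AS}.
\end{remark*}

We prove a stronger, local statement: on almost every short interval, $\mu$ is orthogonal to all words of the system at once.

\begin{alphatheorem}\label{thm:B}
Let $(X,T)$ be either
\begin{enumerate}[label=\textup{(\roman*)}]
\item the subshift generated by a morphic sequence, or
\item a linearly recurrent subshift such that $T^p$ is minimal for all but finitely many primes $p$.
\end{enumerate}
Then for every $F\in C(X)$ we have
$$
\sup_{N\ge H}\ \sup_{\alpha\in\RR}\ \EE_{n<N}\ \sup_{x\in X}\abs{\EE_{h<H}\mu(n+h)e(h\alpha)F(T^hx)}\to0\quad\text{as }H\to\infty.
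$$
In particular, \eqref{eq:sarnak} holds uniformly in $x\in X$.
\end{alphatheorem}

\begin{remark*}
The case $\alpha=0$ gives the strong MOMO property of \cite{EKLR}. Our proof uses compactness and yields no rate of convergence. We do not prove that the assumption on $T^p$ in (ii) can be dropped.
\end{remark*}

Several ingredients come from earlier work. We use the criterion of K\'atai \cite{Kat} and Bourgain--Sarnak--Ziegler \cite{BSZ}, and verify it through an averaged form of the asymptotic orthogonality of powers introduced in \cite{ELR17}. The deep arithmetic input is the extension of the Matom\"aki--Radziwi\l\l\ theorem \cite{MR} to progressions, due to Kanigowski, Lema\'nczyk and Radziwi\l\l\ \cite{KLR}. Return times of towers were used to separate the powers of rank one systems in \cite{ELR14}, and to bound exponential sums over substitution words in \cite{Hos,BS}. Averaging a shift over its prime multiples, with the help of the additive energy of the primes, is an idea of Tao \cite{Tao}. What is new is the argument, described in Section \ref{sec:outline}, which shows that a return time for $T^p$ cannot also serve $T^q$ for many primes $q$.

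\subsection*{Notation}
We write $\NN_0=\NN\cup\{0\}$, $[N]=\{0,\dots,N-1\}$ and $e(\theta)=e^{2\pi i\theta}$. The distance from $\theta$ to $\ZZ$ is $\norm{\theta}$. The symbol $\EE$ denotes an average over a finite set, and $\EE_{n<N}$ is the average over the integers $0\le n<N$. We put $\mu(n)=0$ for $n\le0$. For finitely supported $g\colon\ZZ\to\CC$ we let $\hat g(\theta)=\sum_mg(m)e(m\theta)$.

The letters $p,q,\ell$ denote primes, $\cQ=\cQ(P)$ is the set of primes in $[P,2P]$, and $V(u)=\sum_{\ell\mid u}1/\ell$. The symbols $\ll$, $\asymp$, $O(\cdot)$ and $o(\cdot)$ have their usual meaning. Implied constants may depend on the substitution or hierarchy under consideration.

\section{Definitions}\label{sec:def}

\subsection*{Morphic sequences}
A \emph{substitution} $\sigma$ on a finite alphabet $\Sigma$ assigns a nonempty word to each letter, and acts on words by concatenation. If $\sigma(y_0)$ begins with $y_0$ and has length at least $2$, then the words $\sigma^n(y_0)$ converge to a fixed point $y\in\Sigma^{\NN_0}$. A sequence is \emph{morphic} if it has the form $a(n)=\tau(y_n)$ for such a $y$ and a map $\tau$ on $\Sigma$. Allowing $\sigma$ to erase letters gives the same class of sequences \cite[Sec.\ 7.7]{AS}. The subshift generated by a sequence is the closure of its orbit under the shift $T$.

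A subshift is \emph{linearly recurrent} if there is $K$ such that, for every $n$, each of its words of length $n$ occurs in each of its words of length $Kn$.

\subsection*{Hierarchies}
We will only use the way in which long blocks are assembled from shorter ones. A \emph{hierarchy} consists of the following data for each $k\ge1$:
\begin{enumerate}
\item a finite nonempty set $\cA_k$ of types, with lengths $h_{k,\ta}\in\NN$ for $\ta\in\cA_k$; an interval of $h_{k,\ta}$ integers labelled by $\ta$ is called a \emph{$k$-tile of type $\ta$};
\item for each $\tb\in\cA_{k+1}$, a family of disjoint $k$-tiles contained in $[h_{k+1,\tb}]$.
\end{enumerate}
By translating and iterating, every $l$-tile contains a definite family of $k$-tiles for each $k\le l$. Put $H_k=\min_\ta h_{k,\ta}$. Let $\cU_k$ be the set of $u\in\NN$ such that some $(k+1)$-tile contains two $k$-tiles $I$ and $I+u$ of the same type.

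\begin{definition}
A hierarchy is \emph{bounded} if there are a constant $C$, a summable sequence $(\e_k)$ and a finite set of primes $\cS$ such that for all $k$:
\begin{enumerate}[label=(H\arabic*)]
\item $\abs{\cA_k}\le C$, and $h_{k+1,\tb}\le CH_k$ for all $\tb$;
\item every $(k+1)$-tile contains at least two $k$-tiles of each type;
\item in every $(k+1)$-tile, the proportion of points outside the $k$-tiles is at most $\e_k$;
\item all prime factors of $\gcd(\cU_k)$ lie in $\cS$.
\end{enumerate}
\end{definition}

It follows that $2h_{k,\ta}\le H_{k+1}\le CH_k$ and $\abs{\cU_k}\ll1$. We put $\e_k^*=\sum_{j\ge k}\e_j$.

A \emph{position function of level $k$} is a collection $\phi$ of words $\phi_{k,\ta}\colon[h_{k,\ta}]\to\CC$, $\ta\in\cA_k$. For $l>k$ we define $\phi_{l,\tb}\colon[h_{l,\tb}]\to\CC$ by writing $\phi_{k,\ta}$ on every $k$-tile of type $\ta$, and $0$ elsewhere. In this way $\phi$ is also a position function of level $l$. Words are extended to $\ZZ$ by $0$.

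\subsection*{Measure-preserving systems}
A \emph{model} of a bounded hierarchy is an invertible probability-preserving system $(X,\nu,T)$, with measurable sets $B_{k,\ta}$, such that the following hold up to null sets.
\begin{enumerate}
\item For each $k$, the sets $T^iB_{k,\ta}$ with $\ta\in\cA_k$ and $i\in[h_{k,\ta}]$ are disjoint. They form the \emph{$k$-towers}.
\item $B_{k,\ta}$ is the union of the sets $T^iB_{k+1,\tb}$ for which $i$ is the first point of a $k$-tile of type $\ta$ in $[h_{k+1,\tb}]$.
\item Position functions are dense in $L^2(\nu)$. Here $\phi$ is identified with the function equal to $\phi_{k,\ta}(i)$ on $T^iB_{k,\ta}$ and to $0$ off the $k$-towers.
\end{enumerate}
The $k$-towers then have total measure at least $1-\e_k^*$. By (H1) and (H2), $\nu(B_{k,\ta})\gg1/H_k$ for large $k$. We write $Tf=f\circ T$.

A \emph{joining} of $T^p$ and $T^q$ is a $T^p\times T^q$-invariant probability measure on $X\times X$ with both marginals equal to $\nu$. For $f\in L^\infty(\nu)$ we put
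$$
\cor_f(p,q)=\sup_{J,\chi}\abs{\int\chi(x,x')f(x)\overline{f(x')}\,dJ(x,x')},
$$
where $J$ runs over these joinings and $\chi$ over the eigenfunctions of $(T^p\times T^q,J)$ with $\abs\chi\le1$. If $\abs f,\abs\psi\le1$, then
\begin{equation}\label{eq:cont}
\abs{\cor_f(p,q)-\cor_\psi(p,q)}\le2\norm{f-\psi}_2 .
\end{equation}
Finally, we call $f$ \emph{uniformly balanced} if for every $B$
$$
\sup_{u\in\NN,\ V(u)\le B}\norm{\EE_{i<L}T^{iu}f}_2\to0\quad\text{as }L\to\infty.
$$

\section{Outline}\label{sec:outline}

Theorem \ref{thm:A} and the last assertion of Theorem \ref{thm:B} follow from the first assertion of Theorem \ref{thm:B}. Indeed, an average over $[N]$ differs by $O(H/N)$ from the mean of the averages over the windows $n+[H]$, $n<N$. In Section \ref{sec:morphic} we reduce Theorem \ref{thm:B} to the following statement about hierarchies.

\begin{alphatheorem}\label{thm:C}
Let $\phi$ be a position function of a bounded hierarchy. Let $\Theta(k)$ be the supremum of
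$$
\frac1N\sum_{I}\abs{\sum_{n\in I}\mu(n)e(n\alpha)\phi_{k,\ta(I)}(n-\min I)}
$$
over all $N\in\NN$, $\alpha\in\RR$ and all families of disjoint $k$-tiles $I\subset[N]$, where $\ta(I)$ is the type of $I$. Then $\Theta(k)\to0$ as $k\to\infty$.
\end{alphatheorem}

If this failed, then projecting $\mu$ onto a model of the hierarchy would give a nonzero function $f$, which is uniformly balanced by \cite{KLR}. Multiplicativity would force $\cor_f(p,q)$ to be large for many pairs of comparable primes. This is carried out in Section \ref{sec:reduction}, and it contradicts our main technical result.

\begin{proposition}\label{prop:powers}
Let $(X,\nu,T)$ be a model of a bounded hierarchy, and let $f\in L^\infty(\nu)$ be uniformly balanced. Then
$$
\max_{p\in\cQ(P)}\ \EE_{q\in\cQ(P)}\cor_f(p,q)\to0\quad\text{as }P\to\infty.
$$
\end{proposition}

Here is the idea of the proof. At each level $k$ there is a return time $u_k\asymp H_k$ and a weight $\omega_k$, with integral bounded below, such that $T^{u_k}f\approx f$ on the support of $\omega_k$. Fix $p$ and choose levels $k'<k$ with $u_{k'}\equiv u_k\bmod p$. Then $t=(u_k-u_{k'})/p$ is a partial return time for $T^p$. (For the Thue--Morse sequence one may think of $t=(2^k-2^{k'})/p$.) A joining which correlates $T^p$ with $T^q$ carries this return time over, so that $f$ correlates with $T^{qt}f$. As $t$ does not depend on $q$, we can average over $q$. In Section \ref{sec:spread} we show that $f$ does not correlate with $T^{qt}f$ for most $q$.

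The difficulty is that the correlation supplied by the joining is twisted in two ways. Its sign may depend on the residue class modulo $q$, and it carries the weight $\omega_{k'}$ dilated by $p/q$. Both twists are removed by counting quadruples of primes with $q_1+q_4=q_2+q_3$. For the first twist we use the Chinese remainder theorem. For the second we show in Section \ref{sec:flows} that four generic dilates of $\omega_{k'}$ are independent. The pieces are put together in Section \ref{sec:powers}.

\section{Preliminaries}\label{sec:prelim}

We begin with the orthogonality criterion of \cite{Kat,BSZ}, in a form which involves only primes of comparable size.

\begin{lemma}\label{lem:katai}
For every $\delta>0$ there is $\eta\in(0,1/2)$ with the following property. For every $P_0$ there is a finite set of real numbers $P\ge P_0$ such that, whenever $N$ is large in terms of $\delta$ and $P_0$, $\abs{a(n)}\le1$ and $\abs{\EE_{n<N}\mu(n)a(n)}\ge\delta$, one of these numbers satisfies
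$$
\EE_{P<p,q\le P'}\abs{\EE_{n<N/P'}a(pn)\overline{a(qn)}}\ge\frac{\delta^2}4,\qquad P'=(1+\eta)P.
$$
\end{lemma}

\begin{proof}
We may assume that $P_0$ is large. Take finitely many adjacent intervals $(P,P']$ with $P\ge P_0$, such that the sum $\Lambda$ of the reciprocals of the primes in them is large. By the Tur\'an--Kubilius inequality,
$$
\EE_{n<N}\mu(n)a(n)=\frac1{\Lambda N}\sum_p\sum_{n<N/p}\mu(pn)a(pn)+O(\Lambda^{-1/2}).
$$
For $p\in(P,P']$ the inner sum is $-\sum_{n<N/P'}\mu(n)a(pn)+O((\eta+1/P_0)N/p)$. If $\eta$, $1/P_0$ and $1/\Lambda$ are small in terms of $\delta$, it follows that
$\EE_{n<N/P'}\abs{\EE_{P<p\le P'}a(pn)}\ge\delta/2$ for one of the intervals. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{theorem}[{\cite[Thm.\ 3.1]{KLR}}]\label{thm:KLR}
For every $\e\in(0,1/100)$ there is $L_0$ such that the following holds. Let $L\ge L_0$ and $u\in\NN$ satisfy $V(u)\le(1-\e)\sum_{\ell\le L}1/\ell$. If $N$ is large in terms of $L$ and $u$, then for some $0\le z<Lu$
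$$
\sum_{0\le j\le N/(Lu)}\ \sum_{0\le r<u}\abs{\sum_{0\le i<L}\mu(z+jLu+r+iu)}<\e N.
$$
\end{theorem}

\begin{corollary}\label{cor:KLR}
For every $B$ we have
$$
\lim_{L\to\infty}\ \sup_{V(u)\le B}\ \limsup_{N\to\infty}\ \sup_{\beta\in\RR}\ \EE_{n<N}\abs{\EE_{i<L}\mu(n+iu)e(i\beta)}=0.
$$
\end{corollary}

\begin{proof}
First let $\beta=0$, and apply Theorem \ref{thm:KLR} with a fixed length $L_1=L_1(\e,B)$. Apart from at most $2L_1$ terms, the progression $n+u[L]$ is a union of progressions appearing in that theorem, and each of those is used by at most $L$ values of $n$. So the upper limit in $N$ is at most $\e+2L_1/L$.

For general $\beta$, let $b(n)=\EE_{i<L}\mu(n+iu)e(i\beta)$. Suppose that $\EE_{n<N}\abs{b(n)}^2\ge2\delta$, with $N$ large in terms of $\delta$, $L$ and $u$. The sequence $a(n)=\EE_{i<L}e(i\beta)\overline{b(n-iu)}$ then satisfies
$$
\abs{\EE_{n<N}\mu(n)a(n)}\ge\delta,\qquad a(n+u)=e(\beta)a(n)+O(1/L).
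$$
By Lemma \ref{lem:katai} there are distinct $p,q\ll_\delta1$ such that a long average of $a(pn)\overline{a(qn)}$ has modulus at least $\delta^2/8$. Replacing $n$ by $n+u$ in this average gives $\norm{d\beta}\ll_\delta1/L$, where $d=\abs{p-q}$. Hence $e(i\beta)$ is nearly constant on progressions of difference $d$ and length $\sqrt L$, and
$$
\EE_{n<N}\abs{b(n)}\le\EE_{n<N}\abs{\EE_{i<\sqrt L}\mu(n+idu)}+O_\delta(L^{-1/2}).
$$
Since $V(du)\le B+O_\delta(1)$, the case $\beta=0$ shows that $L$ is bounded in terms of $\delta$ and $B$.
\end{proof}

Let $\cE$ be the set of $\bq=(q_1,q_2,q_3,q_4)\in\cQ^4$ with $q_1+q_4=q_2+q_3$, and write
$$
\sumq=\frac{\log^4P}{P^3}\sum_{\bq\in\cE}.
$$
If $0<\e\le1$ is fixed, $P$ is large and $I_1,I_2,I_3$ are intervals of length $\e P$, then
\begin{equation}\label{eq:sieve}
\sumq 1_{I_1}(q_1)1_{I_2}(q_2)1_{I_3}(q_3)\ll\e^3 .
\end{equation}
Indeed, by the upper bound sieve \cite{HR}, an interval $I$ contains $\ll\frac{d}{\varphi(d)}\abs I/\log^2\abs I$ pairs of primes with a given difference $d\ge1$. Thus $\int_0^1|\sum_{q\in I}e(q\theta)|^4d\theta\ll\abs I^3/\log^4\abs I$, and \eqref{eq:sieve} follows from H\"older's inequality, as $q_4$ is confined to an interval of length $3\e P$.

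The next lemma will be used to remove the twists.

\begin{lemma}\label{lem:cycles}
Let $M=Dt$ with $D,t\in\NN$ and $D\le P$. Let $g\colon\ZZ\to\CC$ satisfy $\abs g\le1$, and let $c_q\colon[M]\to\CC$ for $q\in\cQ$. For $\bq\in\cE$ put
$$
\Xi(\bq)=\max_{i,i'\in[D]}\abs{\EE_{m<t}(c_{q_1}\bar c_{q_2})(m+it)\,(\bar c_{q_3}c_{q_4})(m+i't)}.
$$
Then
$$
\abs{\EE_{q\in\cQ}\EE_{m<M}c_q(m)g(m)\overline{g(m+qt)}}^4\ll\frac PD\sumq\Xi(\bq).
$$
\end{lemma}

\begin{proof}
For $m\in[t]$, let $A_m$ be the matrix indexed by $(i,j)\in[D]\times[3P]$ whose entry is $c_{j-i}(m+it)$ if $j-i\in\cQ$, and $0$ otherwise. The average on the left equals
$$
\frac1{D\abs\cQ}\EE_{m<t}\sum_{i,j}A_m(i,j)g(m+it)\overline{g(m+jt)},
$$
so its modulus is at most $\sqrt{3P/D}\,\abs\cQ^{-1}\EE_m\norm{A_m}$. The operator norm satisfies
$$
\norm{A_m}^4\le\operatorname{tr}(A_mA_m^*)^2=\sum_{i,i',j,j'}A_m(i,j)\overline{A_m(i,j')}\,\overline{A_m(i',j)}A_m(i',j').
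$$
A nonzero term has $(j-i,j'-i,j-i',j'-i')\in\cE$, and each $\bq$ arises at most $D$ times. Hence $\EE_m\norm{A_m}^4\le D\sum_{\bq\in\cE}\Xi(\bq)$. It remains to use $\abs\cQ\asymp P/\log P$.
\end{proof}

We also need some basic properties of bounded hierarchies. Part (ii) below is the estimate from \cite{Hos,BS} mentioned in the introduction.

\begin{lemma}\label{lem:basic}
Let $(X,\nu,T)$ be a model of a bounded hierarchy, and let $\phi$ be a position function of level $k$ with $\abs\phi\le1$. For $l\ge k$ put $\rho_l(\theta)=\max_\tb|\hat\phi_{l,\tb}(\theta)|/h_{l,\tb}$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The mean value of the word $\phi_{l,\tb}$ is $\int\phi\,d\nu+O\big((1-1/C)^{l-k}+\e_k^*\big)$.
\item We have $\rho_{l+1}\le\rho_l$. There is $c>0$, depending only on $C$, such that $\rho_{l+2}(\theta)\le(1-c\norm{u\theta}^2)\rho_l(\theta)$ for all $u\in\cU_l$.
\item $T^p$ is ergodic for every prime $p\notin\cS$.
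\end{enumerate}
\end{lemma}

\begin{proof}
(i) Up to an error $\e_l$, each mean value at level $l+1$ is a convex combination of the mean values at level $l$, with all coefficients at least $1/C$. So, up to a total error $\e_k^*$, the convex hulls of the mean values are nested, and their diameters shrink by a factor $1-1/C$ at each step. The integral of $\phi$ is the limit as $l\to\infty$ of convex combinations of the mean values at level $l$.

(ii) For $l'>l$, the function $\hat\phi_{l',\tb}(\theta)$ is the sum of $e(\theta\min I)\hat\phi_{l,\ta(I)}(\theta)$ over the $l$-tiles $I$ in $[h_{l',\tb}]$. This gives the first claim. By (H2), every $(l+2)$-tile contains two $l$-tiles $I$ and $I+u$ of the same type $\ta$. Together they contribute at most $\abs{1+e(u\theta)}h_{l,\ta}\rho_l(\theta)$, and $h_{l,\ta}\ge h_{l+2,\tb}/C^2$. This gives the second claim.

(iii) Let $0<i<p$. By (H4), each $\cU_l$ contains an element $u$ with $\norm{ui/p}\ge1/p$, so $\rho_l(i/p)\to0$. Together with (i), in which $k$ may be taken arbitrarily large, this shows that the mean of $\phi_{l,\tb}$ on each residue class modulo $p$ tends to $\int\phi\,d\nu$ as $l\to\infty$. Since the $l$-towers exhaust $X$, we get $\EE_{n<N}T^{pn}\phi\to\int\phi\,d\nu$ in $L^1$. Position functions are dense, so $T^p$ is ergodic.
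\end{proof}

\section{Reduction to joinings}\label{sec:reduction}

\begin{proof}[Proof of Theorem \ref{thm:C}, assuming Proposition \ref{prop:powers}]
Suppose that $\Theta(k)\not\to0$. Take $k_r\to\infty$, together with $N_r$, $\alpha_r$ and families of $k_r$-tiles for which the sums in Theorem \ref{thm:C} are bounded below. After discarding some of the tiles, we may assume that these sums are bounded below in modulus even without the absolute values. Note that $N_r\ge H_{k_r}\to\infty$. We may assume that $\alpha_r$ converges modulo $1$. Put $\mu_r(n)=\mu(n)e(n\alpha_r)$.

\smallskip
\textit{Step 1. A model.}
Let $\Omega$ be the compact space of sequences whose $k$-th term is either a symbol $*$ or a pair $(\ta,i)$ with $\ta\in\cA_k$ and $i\in[h_{k,\ta}]$. Define $x_r\in\Omega^\ZZ$ as follows. The $k$-th term of $x_r(n)$ is $(\ta,i)$ if $k\le k_r$ and $n=\min I+i$ for a $k$-tile $I$ of type $\ta$ inside the $r$-th family, with $i\in[h_{k,\ta}]$. Otherwise it is $*$. Passing to a subsequence, we may assume that
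$$
\EE_{n<N_r}\delta_{(T^nx_r,\,T^n\mu_r)}\to\kappa
$$
weakly on $\Omega^\ZZ\times\{z\in\CC:\abs z\le1\}^\ZZ$, where $T$ is the shift. Let $\nu_0$ be the first marginal of $\kappa$.

A position function of level $k$ defines a continuous function on $\Omega^\ZZ$, which reads the $k$-th term of $x(0)$ and vanishes when that term is $*$. Put $\pi(x,z)=z(0)$. Our assumption says that $\int\pi\phi\,d\kappa\ne0$.

Let $X$ be the set of $x$ such that some term of $x(0)$ is not $*$. Then $\nu_0(X)>0$; let $\nu$ be the normalised restriction of $\nu_0$ to $X$. Let $B_{k,\ta}$ be the set where the $k$-th term of $x(0)$ is $(\ta,0)$. The first two properties of a model are relations between clopen sets which hold along the orbit of $x_r$ for large $r$, so they hold almost everywhere. The set of $x$ for which $0$ lies in a $k$-tile, within distance $D$ of its ends, has measure $O(D/H_k)$. Hence for almost every $x\in X$ the $k$-tiles containing $0$ increase to $\ZZ$. It follows that $X$ is invariant, and that each term of each $x(n)$ is determined by the position of $0$ in its $k$-tile for large $k$. So position functions are dense, and $(X,\nu,T)$ is a model.

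\smallskip
\textit{Step 2. The projection of $\mu$.}
Let $f$ be the restriction to $X$ of the conditional expectation of $\bar\pi$ with respect to the first coordinate. Then $\abs f\le1$, and for every position function $\psi$
\begin{equation}\label{eq:proj}
\EE_{n<N_r}\mu_r(n)\psi(T^nx_r)\to\int_X\bar f\psi\,d\nu_0 .
\end{equation}
Taking $\psi=\phi$ shows that $f\ne0$. Conditional expectation is a contraction and commutes with $T$, so
$$
\int_X\abs{\EE_{i<L}T^{iu}f}^2d\nu_0\le\lim_{r\to\infty}\EE_{n<N_r}\abs{\EE_{i<L}\mu(n+iu)e(iu\alpha_r)}^2 .
$$
By Corollary \ref{cor:KLR}, $f$ is uniformly balanced.

\smallskip
\textit{Step 3. Multiplicativity.}
Put $\delta=\frac12\int_X\abs f^2d\nu_0$. Choose a position function $\psi$ with $\abs\psi\le1$ and $\norm{f-\psi}_{L^2(\nu)}\le\delta^2/20$. By \eqref{eq:proj}, Lemma \ref{lem:katai} applies to $a_r(n)=e(n\alpha_r)\psi(T^nx_r)$ for large $r$. So there are arbitrarily large $P$ for which its conclusion holds for infinitely many $r$.

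Fix such a $P$ beyond $\cS$, and $p,q\in(P,P']$. Along a subsequence, the measures
$$
\EE_{n<N_r/P'}\delta_{(T^{pn}x_r,T^{qn}x_r)}\quad\text{and}\quad
\EE_{n<N_r/P'}e((p-q)n\alpha_r)\,\delta_{(T^{pn}x_r,T^{qn}x_r)}
$$
converge to $J$ and $\chi J$, where $J$ is $T^p\times T^q$-invariant and $\chi$ is zero or an eigenfunction, with $\abs\chi\le1$. The marginals of $J$ are at most $P'\nu_0$. Hence the restriction of $J$ to $X\times X$ is invariant, and its marginals are absolutely continuous with respect to $\nu$. By Lemma \ref{lem:basic}(iii), this restriction is a joining multiplied by a constant in $[0,1]$. Since $\psi$ is continuous and vanishes off $X$, we conclude from \eqref{eq:cont} that
$$
\limsup_{r\to\infty}\abs{\EE_{n<N_r/P'}a_r(pn)\overline{a_r(qn)}}\le\cor_\psi(p,q)\le\cor_f(p,q)+\frac{\delta^2}{10}.
$$
Therefore $\EE_{P<p,q\le P'}\cor_f(p,q)\ge\delta^2/10$ for arbitrarily large $P$. The primes in $(P,P']$ form a proportion $\gg_\delta1$ of $\cQ(\lfloor P\rfloor)$, so this contradicts Proposition \ref{prop:powers}.
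\end{proof}

\section{Spreading of the spectrum}\label{sec:spread}

In this section and the next two, $(X,\nu,T)$ is a model of a bounded hierarchy, $f$ is uniformly balanced, and $\abs f\le1$. The parameter $P$ tends to infinity through the integers, and $o(\cdot)$ refers to this limit. For each $P$ we fix a position function $\phi$ of level $P$ such that $\abs\phi\le1$ and $\norm{f-\phi}_2=o(1)$.

\begin{proposition}\label{prop:shifts}
Let $2P\le k\le P^3$, and let $t\asymp H_k/P$ and $M\le Pt$ be positive integers. For $x\in X$ put $g(m)=\phi(T^mx)$. Then, uniformly for almost all $x$,
$$
\EE_{q\in\cQ}\abs{\sum_{m\in[M]}g(m)\overline{g(m+qt)}}=o(H_k).
$$
\end{proposition}

We will derive this from the following estimate.

\begin{lemma}\label{lem:spread}
Let $k$ and $t$ be as above, and let $K$ be fixed. Uniformly for $\ta\in\cA_k$ and for sets $E\subset\RR/\ZZ$ of measure at most $K/P$,
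$$
\int_0^11_E(t\theta)\,|\hat\phi_{k,\ta}(\theta)|^2d\theta=o(H_k).
$$
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:shifts}, assuming Lemma \ref{lem:spread}]
The sequence $g$ is a sum of translates of the words $\phi_{k,\ta}$, placed on disjoint intervals. Let $g_2$ be the sum of the $O(1)$ translates whose intervals meet $[3Pt]$, and let $g_1=g1_{[M]}$. For suitable $\zeta_q$ of modulus $1$, the quantity to be estimated is
$$
\int_0^1\hat g_1(\theta)\overline{\hat g_2(\theta)}S(t\theta)\,d\theta,\qquad S(\beta)=\EE_{q\in\cQ}\zeta_qe(q\beta).
$$
Fix $\e>0$. By \eqref{eq:sieve}, $\int_0^1\abs S^4\ll1/P$, so the set $E=\{\abs S>\e\}$ has measure $O(\e^{-4}/P)$. By the Cauchy--Schwarz inequality and Parseval's identity, the $\theta$ with $t\theta\notin E$ contribute $O(\e H_k)$. By Lemma \ref{lem:spread}, the other $\theta$ contribute $o(H_k)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:spread}]
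Let $k_1$ be the largest level with $H_{k_1}\le t$. Then $H_{k_1}\asymp t$ and $k-k_1\asymp\log P$; in particular $k_1\ge P$. Put $L=\lceil\log\log P\rceil$. For $k_1\le j\le(k_1+k)/2$ let
$$
Z_j=\{\theta:\norm{u\theta}\le L^{-3}\text{ for all }u\in\cU_j\}.
$$

\textit{Step 1. Each $Z_j$ carries little mass.}
Let $v=\sum_{u\in\cU_j}n_uu$, where the $n_u$ are independent and uniformly distributed in $\{1,\dots,L\}$. By (H4), a prime $\ell\notin\cS$ divides $v$ with probability at most $1/\ell+1/L$. So the expected contribution to $V(v)$ of the primes $\ell\le P^4$ is $O(1+L^{-1}\log\log P)=O(1)$. Larger primes contribute $O(1)$, because $\log v\ll P^3$. We can therefore fix a choice of $v$ with $V(v)\ll1$.

For $\theta\in Z_j$ we have $\norm{v\theta}\ll L^{-2}$, and hence $\abs{\EE_{i<L}e(iv\theta)}\ge1/2$. Thus
$$
\int_{Z_j}|\hat\phi_{k,\ta}|^2\le4\sum_{m\in\ZZ}\abs{\EE_{i<L}\phi_{k,\ta}(m+iv)}^2
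\le\frac4{\nu(B_{k,\ta})}\norm{\EE_{i<L}T^{iv}\phi}_2^2+O(Lv).
$$
The norm is $o(1)$, since $f$ is uniformly balanced and $\norm{f-\phi}_2=o(1)$. Also $Lv\ll L^22^{j-k}H_k=o(H_k)$. So the integral is $o(H_k)$, uniformly in $j$. Consequently, the set $Z$ of those $\theta$ which lie in at least half of the sets $Z_j$ satisfies $\int_Z|\hat\phi_{k,\ta}|^2=o(H_k)$.

\smallskip
\textit{Step 2. The remaining frequencies.}
For $\theta\notin Z$, Lemma \ref{lem:basic}(ii) gives
$$
\rho_k(\theta)\le\exp(-c'L^{-6}\log P)\rho_{k_1}(\theta)=o(1)\,\rho_{k_1}(\theta)
$$
with a constant $c'>0$. The words $\phi_{k_1,\tb}$ have length $O(t)$, so Parseval's identity on $\ZZ/t\ZZ$ yields
$$
\int_0^11_E(t\theta)|\hat\phi_{k_1,\tb}(\theta)|^2d\theta
=\int_E\EE_{i<t}\abs{\hat\phi_{k_1,\tb}\Big(\frac{\beta+i}t\Big)}^2d\beta\ll\frac{Kt}P.
$$
Hence $\int_0^11_E(t\theta)\rho_{k_1}(\theta)^2d\theta\ll K/(Pt)\ll K/H_k$. Since $|\hat\phi_{k,\ta}|\ll H_k\rho_k$, the $\theta\notin Z$ also contribute $o(H_k)$.
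\end{proof}

\section{Independence of dilates}\label{sec:flows}

We now define the weights. For each $k$, fix a type $\tb_k\in\cA_{k+1}$ and two $k$-tiles $I_k$ and $I_k+u_k$ in $[h_{k+1,\tb_k}]$ of the same type $\ta_k$, with $u_k>0$. Then $u_k\asymp H_k$. Let $\omega_k$ be the position function of level $k+1$ whose word of type $\tb_k$ takes the value
$$
\max\big(0,\,1-\abs{4i/h_{k,\ta_k}-2}\big)
$$
at the point $\min I_k+i$ of $I_k$, and which vanishes everywhere else. It is supported on the middle half of $I_k$, and for large $k$
\begin{equation}\label{eq:omega}
0\le\omega_k\le1,\qquad\abs{T\omega_k-\omega_k}\ll1/H_k,\qquad\gamma_k:=\int\omega_k\,d\nu\gg1 .
\end{equation}

For $j\ge1$, let $\cF_{k,j}$ be the set of functions $\ZZ\to\RR$ obtained as follows: choose any family of disjoint $(k+j)$-tiles, write the word $(\omega_k)_{k+j,\ta}-\gamma_k$ on each tile of type $\ta$, and write $0$ outside the tiles. This set is invariant under translation.

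\begin{proposition}\label{prop:dilates}
Let $P\to\infty$ along a sequence, and let $p\in\cQ$ and $k\ge P$ depend on $P$. For $\bq\in\cE$ put $Q=q_1q_2q_3q_4$ and
$$
\Xi_j(\bq)=\sup\bigg\{\Big|\EE_{n<N}\prod_{i=1}^4F_i\Big(\frac{pQ}{q_i}n\Big)\Big|\ :\ F_1,\dots,F_4\in\cF_{k,j},\ N\ge H_{k+j}\bigg\}.
$$
Then there is a subsequence along which $\displaystyle\lim_{j\to\infty}\limsup_{P\to\infty}\sumq\Xi_j(\bq)=0$.
\end{proposition}

After rescaling, this becomes a statement about a flow. We use two classical facts. The first is the Furstenberg--Zimmer theorem \cite{Fur,Zim}. An ergodic flow $(Y,\fm,(S_t))$ has a measurably distal factor $\mathcal D$, containing all eigenfunctions, over which it is relatively weakly mixing. Let $\Pi$ be the orthogonal projection onto the closed span of the eigenfunctions. If $h$ is bounded and $\mathbb E(h\mid\mathcal D)=0$, then relative weak mixing gives
\begin{equation}\label{eq:rwm}
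\frac1A\int_{-A}^A\norm{\Pi(\bar h\,S_vh)}_2\,dv\to0\quad\text{as }A\to\infty.
\end{equation}
The second is Berg's theorem (\cite{Ber}; see \cite{MRR}): if one of two transformations is measurably distal and their product is ergodic, then the product measure is their only joining. This also applies to flows, by passing to a time-$t$ map for which the product is ergodic.

\begin{lemma}\label{lem:flows}
Let $(Y,\fm,(S_t))$ be an ergodic flow. Suppose that there are $t_n\to\infty$ and measurable $\chi_n\colon Y\to[0,1]$ such that $\liminf\int\chi_n\,d\fm>0$ and
$$
\norm{S_v\chi_n-\chi_n}_2\to0,\qquad\norm{\chi_n\cdot(S_{t_n}h-h)}_2\to0
$$
for all $v\in\RR$ and $h\in L^2(\fm)$. Then for Lebesgue almost every point of the cone
$\{z\in(0,\infty)^4:z_1+z_4=z_2+z_3\}$, the product measure is the only joining of the four flows $(S_{t/z_i})_{t\in\RR}$.
\end{lemma}

\begin{proof}
Choose $z$ at random from a probability distribution equivalent to Lebesgue measure on the cone, and put $s_i=1/z_i$. Each ratio $s_j/s_i$ with $i\ne j$ has an absolutely continuous law. If $\Pi h=0$, then the spectral measure of $h$ has no atoms. By the Riemann--Lebesgue lemma, the expectation of $|\langle S_{t_ns_j/s_i}h,h'\rangle|^2$ then tends to $0$ for every $h'$. Passing to a subsequence of $(t_n)$, we may assume that almost surely
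\begin{equation}\label{eq:weak}
S_{t_ns_j/s_i}h\to0\text{ weakly, whenever }\Pi h=0\text{ and }i\ne j.
\end{equation}
The functions $1/z_1,\dots,1/z_4$ are linearly independent on the cone, and the flow has countably many eigenvalues. So almost surely there is no nontrivial relation $\sum_i\xi_is_i=0$ with eigenvalues $\xi_i\in\RR$, and the product of the four flows is ergodic. Fix $z$ with these properties, and write $Y_i$ for $Y$ with the flow $(S_{s_it})$.

We show by induction on $i$ that every joining $J$ of $Y_1,\dots,Y_i$ is the product measure. By the inductive hypothesis, its projection to the first $i-1$ coordinates is the product measure. Let $(U_t)$ be the joint flow. Let $h=h_1\otimes\dots\otimes h_{i-1}$, where all factors are bounded by $1$ and $\mathbb E(h_j\mid\mathcal D)=0$ for some $j$. We claim that $\psi=\mathbb E_J(h\mid Y_i)$ vanishes.

Put $\tau_n=t_n/s_i$. The assumptions on $\chi_n$, viewed as a function on $Y_i$, and the mean ergodic theorem give
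\begin{equation}\label{eq:lower}
\int\chi_n\bar\psi\,U_{\tau_n}h\,dJ=\int\chi_n\bar\psi\,S_{t_n}\psi\,d\fm=\norm\psi_2^2\int\chi_n\,d\fm+o_{n\to\infty}(1).
\end{equation}
On the other hand, fix $A$. Since $\chi_n$ is almost invariant, the modulus of the left side of \eqref{eq:lower} is at most
$\|\frac1A\int_0^AU_v(\bar\psi\,U_{\tau_n}h)\,dv\|_2+o_{n\to\infty}(1)$. The square of this norm is at most
$$
\frac1A\int_{-A}^A\abs{\big\langle U_{\tau_n}(\bar h\,U_vh),\ \bar\psi\,U_v\psi\big\rangle}\,dv.
$$
The function $\bar h\,U_vh$ is a tensor product whose $j$-th factor is $G_v=\bar h_j\,S_{s_jv}h_j$. If this factor is replaced by $G_v-\Pi G_v$, then by \eqref{eq:weak} the images under $U_{\tau_n}$ tend weakly to $0$ in $L^2(\fm^{i-1})$, and hence in $L^2(J)$. So the upper limit of the last display is at most $\frac1A\int_{-A}^A\norm{\Pi G_v}_2dv$. By \eqref{eq:rwm}, this tends to $0$ as $A\to\infty$. Comparing with \eqref{eq:lower}, we get $\psi=0$.

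Thus, in computing $\int h_1\otimes\dots\otimes h_i\,dJ$ for arbitrary bounded functions, we may replace each $h_j$ with $j<i$ by $\mathbb E(h_j\mid\mathcal D)$. The product of the distal factors of $Y_1,\dots,Y_{i-1}$ is distal, so by Berg's theorem it is independent of $Y_i$ under $J$. Hence $J$ is the product measure.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dilates}]
\textit{Step 1. The limit flow.}
For $j\ge1$ and $\ta\in\cA_{k+j}$ consider the rescaled word
$$
\tau\mapsto(\omega_k)_{k+j,\ta}(\lfloor H_k\tau\rfloor)-\gamma_k,\qquad0\le\tau<h_{k+j,\ta}/H_k.
$$
By (H1), \eqref{eq:omega}, the Arzel\`a--Ascoli theorem and a diagonal argument, we may pass to a subsequence along which the following holds for each $j$. The set $\cA_{k+j}$ (suitably labelled) and the order of the $(k+j)$-tiles in each $(k+j+1)$-tile are eventually constant. Moreover, the rescaled words converge uniformly to functions $W_{j,\ta}$, on intervals of length at least $2^j$, with a common Lipschitz constant. We call these functions $j$-pieces. They all take the same value at their endpoints.

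By (H3), each $(j+1)$-piece is an exact concatenation of $j$-pieces. It contains every $j$-piece at least twice, and is at most $C$ times as long as any of them. By Lemma \ref{lem:basic}(i), the mean values of the $j$-pieces tend to $0$ as $j\to\infty$.

Let $Y$ be the set of functions $y\colon\RR\to[-1,1]$ which are, for every $j$, a concatenation of $j$-pieces. It is nonempty and compact in the topology of locally uniform convergence, and each piece occurs in each $y\in Y$. Let $(S_t)$ be the translation flow on $Y$. Suppose that $\Phi\in C(Y)$ depends only on $y|_{[-D,D]}$. Up to an error $O_\Phi(2^{-j})$, the average of $\Phi(S_\tau y)$ over a $j$-piece of $y$ depends only on the type of the piece. The argument for Lemma \ref{lem:basic}(i) shows that these averages have a common limit as $j\to\infty$. So the flow has a unique invariant probability measure $\fm$, and $\int y(0)\,d\fm(y)=0$.

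Let $t_n$ be the offset between two copies of an $n$-piece inside an $(n+1)$-piece. Every $(n+2)$-piece contains this configuration. Therefore every orbit spends a proportion $\gg1$ of its time in the closed set
$$
E_n=\{y:y(\tau+t_n)=y(\tau)\text{ for }\abs\tau\le2n\},
$$
and $\fm(E_n)\gg1$, for large $n$. The functions $\chi_n=\frac1n\int_0^nS_v1_{E_n}\,dv$ satisfy the hypotheses of Lemma \ref{lem:flows}. Indeed, $\chi_n\cdot(S_{t_n}h-h)\to0$ uniformly for continuous $h$, and such $h$ are dense.

\smallskip
\textit{Step 2. Averaging over the primes.}
For $s\in[1/2,2]^4$ put
$$
\Gamma_L(s)=\sup_{y_1,\dots,y_4\in Y}\abs{\frac1L\int_0^L\prod_{i=1}^4y_i(s_i\tau)\,d\tau}.
$$
This is a continuous function of $s$. Any weak limit, as $L\to\infty$, of the orbit averages appearing here is a joining of the flows $(S_{s_it})$. So $\Gamma_L(s)\to0$ whenever the product measure is their only joining.

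Pass to a further subsequence along which $p/P$ tends to a limit $\vartheta$, and the measures $\sum^*_{\bq}\delta_{\bq/P}$ converge weakly. By \eqref{eq:sieve}, the limit measure is finite and absolutely continuous on the cone of Lemma \ref{lem:flows}. That lemma shows that $\Gamma_L(\vartheta/z_1,\dots,\vartheta/z_4)\to0$ for almost every $z$ with respect to the limit measure. By dominated convergence,
\begin{equation}\label{eq:Gamma}
\lim_{L\to\infty}\lim_{P\to\infty}\sumq\Gamma_L\Big(\frac p{q_1},\dots,\frac p{q_4}\Big)=0.
\end{equation}

\textit{Step 3. Return to the integers.}
Fix $L$ and $j$. In the definition of $\Xi_j(\bq)$, split $[N]$ into blocks of length $\lfloor LH_k/Q\rfloor$ and a remainder of length $o(N)$. On each block the argument of $F_i$ stays in an interval of length at most $2LH_k$. The tiles defining $F_i$ have length at least $2^jH_k$. So, for all but a proportion $O(L2^{-j})$ of the blocks, none of the four intervals contains an endpoint of a tile.

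On such a block, either some $F_i$ vanishes, or each of the four intervals lies inside a tile. In the second case the average over the block is, up to $o(1)$, a Riemann sum with mesh $Q/H_k=o(1)$ for one of the integrals defining $\Gamma_L$. Hence, uniformly in $\bq$,
$$
\Xi_j(\bq)\le\Gamma_L\Big(\frac p{q_1},\dots,\frac p{q_4}\Big)+O(L2^{-j})+o(1).
$$
Sum over $\bq$, let $P$, $j$ and $L$ tend to infinity in this order, and use \eqref{eq:Gamma}.
\end{proof}

\section{Orthogonality of powers}\label{sec:powers}

We now prove Proposition \ref{prop:powers}, by reducing it to the following weighted version of Proposition \ref{prop:shifts}.

\begin{proposition}\label{prop:weighted}
Let $p\in\cQ$, let $P\le k'\le k-P$ and $k\le P^3$, and let $t\asymp H_k/P$ be a positive integer. Put
$$
\mathcal I_q=\sup_J\abs{\int\omega_{k'}(x)\omega_k(x)\,\phi(x')\overline{\phi(T^{qt}x')}\,dJ(x,x')},
$$
where $J$ runs over the joinings of $T^p$ and $T^q$. Then $\EE_{q\in\cQ}\mathcal I_q=o(1)$, uniformly in $p$, $k'$, $k$ and $t$.
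\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:powers}, assuming Proposition \ref{prop:weighted}]
We may assume that $\abs f\le1$, and by \eqref{eq:cont} we may replace $f$ with $\phi$. Fix a large integer $R$, and let $p\in\cQ$. By the pigeonhole principle there are a set $\cK\subset\{P,2P,\dots,2RP^2\}$ of size $R$ and $r_0\in[p]$ such that
$$
u_k=pv_k+r_0,\quad v_k\in\NN_0,\qquad\text{for all }k\in\cK.
$$
These choices do not depend on $q$.

Put $\tilde\omega_k=T^{-u_k}\omega_k$, which is again a position function of level $k+1$. Let $k'<k$ lie in $\cK$. On each $(k'+\lfloor P/2\rfloor)$-tile, $\tilde\omega_k$ is constant up to $o(1)$ by \eqref{eq:omega}, while $\tilde\omega_{k'}$ has mean $\gamma_{k'}+o(1)$ by Lemma \ref{lem:basic}(i). Hence $\int\tilde\omega_{k'}\tilde\omega_k\,d\nu=\gamma_{k'}\gamma_k+o(1)$, and so
\begin{equation}\label{eq:unity}
\norm{\EE_{k\in\cK}\gamma_k^{-1}\tilde\omega_k-1}_2^2\ll\frac1R+o(1).
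\end{equation}

Let $J$ and $\chi$ be as in the definition of $\cor_\phi(p,q)$. Since $\phi$ has level $P\le k$, we have $\phi(T^{u_k}x)=\phi(x)$ whenever $\omega_k(x)\ne0$. Using the invariance of $J$ under $(T^p\times T^q)^{v_k}$, we obtain
$$
\int\chi\,\tilde\omega_k(x)\phi(x)\overline{\phi(x')}\,dJ
=\zeta_k\int\chi\,\phi(T^{-r_0}x)\,\omega_k(T^{-r_0}x)\overline{\phi(T^{qv_k}x')}\,dJ
$$
with $\abs{\zeta_k}=1$. The factor $\chi\,\phi(T^{-r_0}x)$ on the right does not depend on $k$. Divide by $\gamma_k$, average over $k\in\cK$, and apply \eqref{eq:unity} on the left and the Cauchy--Schwarz inequality on the right. This gives
\begin{multline*}
\abs{\int\chi\,\phi(x)\overline{\phi(x')}\,dJ}^2\ll\frac1R+o(1)\\
+\frac1{R^2}\sum_{\substack{k',k\in\cK\\k'<k}}\abs{\int(\omega_{k'}\omega_k)(T^{-r_0}x)\,\phi(T^{qv_{k'}}x')\overline{\phi(T^{qv_k}x')}\,dJ}.
\end{multline*}
The image of $J$ under $T^{-r_0}\times T^{qv_{k'}}$ is again a joining. So each term of the sum is at most the corresponding $\mathcal I_q$, with $t=v_k-v_{k'}=(u_k-u_{k'})/p\asymp H_k/P$. By Proposition \ref{prop:weighted},
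$$
\EE_{q\in\cQ}\cor_\phi(p,q)^2\ll1/R+o(1),
$$
uniformly in $p$. Since $R$ was arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weighted}]
It suffices to show that every sequence of admissible parameters with $P\to\infty$ has a subsequence along which $\EE_q\mathcal I_q\to0$. We take the subsequence given by Proposition \ref{prop:dilates} for the levels $k'$. Fix a small $\eta>0$ and an integer $j\ge1$, and put
$$
M=\lfloor\eta P\rfloor t,\qquad N_q=\lceil M/q\rceil,\qquad\Delta_q=\phi\cdot T^{qt}\bar\phi .
$$

\textit{Step 1. Removing the joining.}
We average the integrand of $\mathcal I_q$ over the first $N_q$ iterates of $T^p\times T^q$. Since $pN_q\asymp\eta H_k$, we may replace $\omega_k(T^{pn}x)$ by $\omega_k(x)$ at a cost of $O(\eta)$. If $\omega_k(x)\ne0$, then $x$ lies at some position $\tau$ in the middle half of a $k$-tile of type $\ta_k$. For small $\eta$, we then have $\omega_{k'}(T^{pn}x)=W(\tau+pn)$ for all $n\in[N_q]$, where $W=(\omega_{k'})_{k,\ta_k}$.

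On the union of its $(k'+j)$-tiles, the word $W$ equals $\gamma_{k'}+F$ for some $F\in\cF_{k',j}$. The complement of this union in $[h_{k,\ta_k}]$ has $o(H_k)$ points and consists of $O(H_k/H_{k'})$ intervals. So it meets any progression of difference $p$ in $o(N_q)$ points. Since the second marginal of $J$ is $\nu$, we obtain
$$
\mathcal I_q\le\int(D_q+D_q')\,d\nu+O(\eta)+o(1),
$$
where
$$
D_q(x)=\abs{\EE_{n<N_q}\Delta_q(T^{qn}x)},\qquad
D_q'(x)=\max_{\tau\in\ZZ}\abs{\EE_{n<N_q}F(\tau+pn)\Delta_q(T^{qn}x)}.
$$
As $\nu$ is $T$-invariant, we may replace $D_q(x)$ by $\EE_{r<q}D_q(T^rx)$ in the integral, and likewise for $D_q'$. We now fix $x$, the same for all $q$, and put $g(m)=\phi(T^mx)$. The estimates below are uniform in $x$ outside a null set.

\smallskip
\textit{Step 2. The oscillating part of the weight.}
There are integers $\tau_{q,r}$ and numbers $\zeta_{q,r}$ of modulus $1$ such that
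$$
\EE_{r<q}D_q'(T^rx)=\EE_{m<M}c_q(m)g(m)\overline{g(m+qt)}+o(1),
$$
where $c_q(r+qn)=\zeta_{q,r}F(\tau_{q,r}+pn)$ for $r\in[q]$. We apply Lemma \ref{lem:cycles}. To estimate $\Xi(\bq)$, split the range of $m$ into progressions $m_0+Qn$, where $Q=q_1q_2q_3q_4$. On each progression, the factor coming from $c_{q_i}$ is a constant of modulus $1$ times $F_i(pQn/q_i)$, where $F_i$ is a translate of $F$. The progressions have at least $\lfloor t/Q\rfloor\ge H_{k'+j}$ terms, because $k-k'\ge P$. Hence $\Xi(\bq)\le\Xi_j(\bq)$, and
$$
\EE_{q\in\cQ}\EE_{r<q}D_q'(T^rx)\ll\bigg(\frac1\eta\sumq\Xi_j(\bq)\bigg)^{1/4}+o(1).
$$

\textit{Step 3. The constant part of the weight.}
In the same way,
$$
\EE_{r<q}D_q(T^rx)=\EE_{m<M}(z_q+c_q(m))g(m)\overline{g(m+qt)}+o(1),
$$
where now $z_q$ is a constant with $\abs{z_q}\le1$, and $c_q$ is a $q$-periodic function of mean zero with $\abs{c_q}\le2$. The constants $z_q$ contribute $o(1)$ on average over $q$, by Proposition \ref{prop:shifts} and since $M\asymp\eta H_k$.

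To the functions $c_q$ we apply Lemma \ref{lem:cycles} again. If $q_1,\dots,q_4$ are distinct, then by the Chinese remainder theorem the product in the definition of $\Xi(\bq)$ has mean zero over its period $Q$. So $\Xi(\bq)\ll P^4/t=o(1)$. Only $O(P^2)$ quadruples in $\cE$ have a repeated entry. Hence $\sum^*_{\bq}\Xi(\bq)=o(1)$, and $\EE_{q\in\cQ}\EE_{r<q}D_q(T^rx)=o(1)$.

\smallskip
Altogether,
$$
\limsup_{P\to\infty}\EE_{q\in\cQ}\mathcal I_q\ll\eta+\bigg(\frac1\eta\limsup_{P\to\infty}\sumq\Xi_j(\bq)\bigg)^{1/4}.
$$
Let $j\to\infty$, using Proposition \ref{prop:dilates}, and then let $\eta\to0$.
\end{proof}

This completes the proof of Theorem \ref{thm:C}.

\section{Morphic and linearly recurrent sequences}\label{sec:morphic}

It remains to find bounded hierarchies in the systems of Theorem \ref{thm:B}. By a \emph{hierarchy of words} we mean a bounded hierarchy together with words $w_{k,\ta}$ of length $h_{k,\ta}$, such that $w_{k+1,\tb}$ reads $w_{k,\ta}$ on each of its $k$-tiles of type $\ta$.

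\begin{proposition}\label{prop:cover}
Let $y$ be a fixed point of a substitution as in Section \ref{sec:def}, or a point of a subshift as in Theorem \ref{thm:B}\textup{(ii)}. Then there are finitely many hierarchies of words and $D\in\NN$ with the following property. Let $\e>0$, let $k$ be large in terms of $\e$, let $H'\in\NN$, and let $H$ be large in terms of all of these. Then every interval of length $H$ in $\NN_0$ contains disjoint subintervals, covering all but $\e H$ of its points, on each of which $y$ reads either a word $w_{k,\ta}$ of one of the hierarchies or a $D$-periodic word of length $H'$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:B}, assuming Proposition \ref{prop:cover}]
The conclusion of the theorem passes to factors, so we may assume that $X$ is the orbit closure of a sequence $y$ as above. By approximation, we may assume that $\abs F\le1$ and that $F$ depends only on the first $s$ letters. The supremum over $x$ may be taken over the orbit of $y$.

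Fix $\e>0$ and a large level $k_0$. For each hierarchy, let $\phi$ be the position function of level $k_0$ obtained by evaluating $F$ along the words $w_{k_0,\ta}$, with the last $s$ values replaced by $0$. For $k\ge k_0$, the values of $F$ along an occurrence of $w_{k,\ta}$ agree with $\phi_{k,\ta}$, except at a proportion $\e_{k_0}^*+s/H_{k_0}\le\e$ of the points. By Theorem \ref{thm:C}, we may fix $k$ so large that $\Theta(k)\le\e$ for each hierarchy and Proposition \ref{prop:cover} applies. By Corollary \ref{cor:KLR}, we may fix $L$ such that for large $N$
\begin{equation}\label{eq:periodic}
\sup_{\alpha}\sum_{n<2N}\abs{\EE_{i<L}\mu(n+iD)e(iD\alpha)}\le\e N.
\end{equation}
Take $H'\ge(LD+s)/\e$, let $H$ be large, and let $N\ge H$ and $\alpha\in\RR$.

Consider the windows $n+[H]$, for $n<N$ in a fixed residue class modulo $H$. They are disjoint subsets of $[2N]$. On each window place a factor of $y$ which attains the supremum over $x$, and decompose it by Proposition \ref{prop:cover}. The resulting $k$-tiles are disjoint, so their contribution to
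$$
\sum_n\ \sup_{x\in X}\abs{\sum_{h\in[H]}\mu(n+h)e(h\alpha)F(T^hx)}
$$
is $O(\e N)$, by the choice of $k_0$ and $k$. On a periodic interval, averaging the sum over the shifts by $iD$, $i\in[L]$, changes it by $O(LD+s)$. So the periodic intervals contribute $O(\e N)$ by \eqref{eq:periodic}. The uncovered points also contribute $O(\e N)$. Summing over the $H$ residue classes and dividing by $HN$, we find that the expression in Theorem \ref{thm:B} is $O(\e)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover} for linearly recurrent subshifts]
We may assume that $y$ is not periodic. Let $K_1$ be a large integer, and let $z_k$ be the prefix of $y$ of length $K_1^k$. The occurrences of $z_k$ cut $y$ into \emph{return words}, which we take as the words $w_{k,\ta}$. By \cite[Thm.\ 24]{DHS}, there are $O(1)$ of them and their lengths are $\asymp\abs{z_k}$, with constants depending only on the subshift. Since $z_k$ is a prefix of $z_{k+1}$, every return word of level $k+1$ is cut canonically into return words of level $k$. This gives (H1) and (H3), with $\e_k=0$. The covering property is immediate.

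Let $w$ be a return word of level $k$. Every occurrence of $wz_k$ starts a $k$-tile of type $w$. Two consecutive occurrences of $wz_k$ in $y$ lie in a factor of length $O(\abs{z_k})$. If $K_1$ is large, then by linear recurrence this factor occurs in every return word of level $k+1$. This gives (H2), and shows that all gaps between consecutive occurrences of $wz_k$ belong to $\cU_k$. If a prime $\ell$ divides $\gcd(\cU_k)$, then all occurrences of $wz_k$ in $y$ are congruent modulo $\ell$, so $T^\ell$ is not minimal. This gives (H4).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover} for fixed points of substitutions]
Say that a letter $\tb$ \emph{reaches} $\tc$ if $\tc$ occurs in $\sigma^n(\tb)$ for some $n\ge0$. The classes of mutually reachable letters are the \emph{components}. We may replace $\sigma$ by a power, and so assume that the incidence matrix of each component is primitive or is the $1\times1$ zero matrix. We call its spectral radius the radius of the component. Let $\lambda_\tb\ge1$ be the largest radius of a component reached by $\tb$.

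We use the standard description of the powers of a nonnegative matrix (see \cite{Sch}). Suppose that $\tb$ reaches $\tc$. Let $\lambda$ be the largest radius on a chain of components from $\tb$ to $\tc$, and let $d$ be the largest number of components of radius $\lambda$ on one such chain. Then, for large $n$,
\begin{equation}\label{eq:growth}
\#\{\text{occurrences of }\tc\text{ in }\sigma^n(\tb)\}\asymp n^{d-1}\lambda^n .
\end{equation}

Call a component \emph{dominant} if its radius exceeds that of every other component which it reaches. A dominant component of radius $1$ is a single letter fixed by $\sigma$. Call $\tb$ \emph{bounded} if the lengths $\abs{\sigma^n(\tb)}$ are bounded, and \emph{growing} otherwise. Passing to a further power, we may assume the following.
\begin{itemize}
\item If $\ta$ and $\tb$ lie in one component of radius greater than $1$, then $\ta$ occurs at least twice in $\sigma(\tb)$.
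\item If $\tb$ is bounded, then $\sigma(\tb)$ consists of letters fixed by $\sigma$.
\item The maps which send a growing letter $\tc$ to the first and to the last growing letter of $\sigma(\tc)$ are idempotent.
\end{itemize}
These properties persist under taking powers.

\smallskip
\textit{Step 1. The hierarchies.}
Let $\cA$ be a dominant component of radius $\lambda>1$. Put $\cA_k=\cA$ and $w_{k,\ta}=\sigma^k(\ta)$. The $k$-tiles in $\sigma^{k+1}(\tb)=\sigma^k(\sigma(\tb))$ are the images of those letters of $\sigma(\tb)$ which lie in $\cA$. Then (H2) holds. By \eqref{eq:growth}, $h_{k,\ta}\asymp\lambda^k$, and the images of the other letters of $\sigma(\tb)$ grow at a smaller exponential rate. This gives (H1) and (H3).

For (H4), choose $\ta,\tb\in\cA$ and a word $w$ beginning with $\ta$ such that $w\ta$ is a factor of $\sigma(\tb)$. Then $v_k=\abs{\sigma^k(w)}\in\cU_k$. Let $r=\abs\Sigma$, and write the characteristic polynomial of the incidence matrix of $\sigma$ as $x^{i}G(x)$ with $G(0)\ne0$. The sequence $(v_k)_{k\ge r}$ satisfies the recurrence with characteristic polynomial $G$. Modulo a prime $\ell\nmid G(0)$, this recurrence can be run backwards. So a prime which divides $r$ consecutive terms of the sequence divides $G(0)v_r$. Now replace $\sigma$ by $\sigma^r$. The new set $\cU_k$ contains $v_{rk},\dots,v_{rk+r-1}$, and (H4) follows.

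\smallskip
\textit{Step 2. Runs of bounded letters.}
We claim that for some $D$, every factor of $y$ made of bounded letters is a concatenation of $O(1)$ words which are $D$-periodic (cf.\ \cite{Pan}). For a growing letter $\tc$, let $\tc'$ be the last growing letter of $\sigma(\tc)$, and let $s(\tc)$ be the word which follows it in $\sigma(\tc)$. For $j\ge2$, the longest suffix of $\sigma^j(\tc)$ made of bounded letters is
$$
s(\tc')\,\sigma(s(\tc'))^{j-2}\,\sigma(s(\tc)).
$$
A symmetric formula holds for prefixes. Now consider two consecutive growing letters in $\sigma^n(y_0)$, and go back to their last common ancestor $\tb$. Then $\sigma(\tb)$ has a factor $\tc_1z\tc_2$, with $z$ made of bounded letters, such that the word between our two letters is the longest bounded suffix of $\sigma^j(\tc_1)$, followed by $\sigma^j(z)$, followed by the longest bounded prefix of $\sigma^j(\tc_2)$, for some $j$. Since $\sigma^j(z)$ has bounded length, the claim follows.

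\smallskip
\textit{Step 3. The covering.}
Suppose that $\tb$ reaches $\tc$, that $\lambda_\tc=\lambda_\tb$, and that the component of $\tc$ is not dominant. Then $\tc$ reaches a further component of radius $\lambda_\tb$. By \eqref{eq:growth}, the frequency of $\tc$ in $\sigma^n(\tb)$ tends to $0$ as $n\to\infty$. This has two consequences.

First, if $\tb$ is growing and $\lambda_\tb=1$, then the proportion of growing letters in $\sigma^n(\tb)$ tends to $0$. Second, let $\lambda_\tb>1$, and cut $\sigma^n(\tb)=\sigma^k(\sigma^{n-k}(\tb))$ into blocks $\sigma^k(\tc)$. By \eqref{eq:growth}, the blocks with $\lambda_\tc<\lambda_\tb$ cover a proportion $O\big(k^{r}\max_\tc(\lambda_\tc/\lambda_\tb)^k\big)$ of it, the maximum being over these letters. So if $k$ is large, and $n$ is large in terms of $k$, then the words $w_{k,\ta}$ from Step 1 cover all but a proportion $\e/2$ of $\sigma^n(\tb)$.

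Finally, cut $y=\sigma^n(y)$ into blocks $\sigma^n(\tb)$, and consider an interval of length $H$. Cover the blocks with $\lambda_\tb>1$ as just described. Removing these blocks, and all remaining growing letters, leaves at most $\delta_nH+O_n(1)$ runs of bounded letters, where $\delta_n\to0$ as $n\to\infty$. By Step 2, each run can be covered by disjoint $D$-periodic intervals of length $H'$, apart from $O(H')$ points. The number of uncovered points is therefore at most
$$
\e H/2+O(H'\delta_nH)+O_{n,H'}(1).
$$
This is less than $\e H$ if $n$, and then $H$, are large enough.
\end{proof}

\end{document}
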